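\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\pip}{\overline{\Pi}^{(+)}}
\newcommand{\veps}{\varepsilon}
\newcommand{\pf}[1]{\medskip\noindent{\it Proof of #1:}\ }
\newcommand{\bbox}{\hfill$\square$\medskip}

\title{Passage of L\'evy Processes across Curved Boundaries at Small Times: Exact Constants and a Kolmogorov Test}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every L\'evy process $X$ and every positive nondecreasing function $b$, we show that $\limsup_{t\downarrow0}X_t^+/b(t)$ is almost surely the infimum of those $a>0$ for which $\int_0^1P(X_t>ab(t))\dd t/t$ converges. For a large class of $b$ this gives a formula in terms of the characteristics of $X$. In particular, $\limsup_{t\downarrow0}X_t/t^\kappa$ is evaluated for all $X$ and all $\kappa>0$. We then decide whether the boundary itself is crossed. Kolmogorov's test for Brownian motion extends to every L\'evy process, once the Gaussian exponent is replaced by a Legendre transform and a term for single large jumps is added. The test covers every boundary $at^\kappa$ with $a>0$ and $0<\kappa<1$, including the critical one.
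\end{abstract}

\section{Introduction}\label{s1}

Let $X=(X_t,t\ge0)$ be a L\'evy process with triplet $(\gamma,\sigma^2,\Pi)$. Deleting the jumps of modulus greater than 1 leaves the path unchanged near 0 and changes $P(X_t\in\cdot)$ by $O(t)$. So we take $\Pi$ to be carried by $[-1,1]$, with $EX_t=\gamma t$. Put $\pip(x)=\Pi((x,\infty))$. We write $X\in bv$ when $X$ has bounded variation, and then $\delta$ is its drift.

A \emph{boundary} is a nondecreasing function $b:(0,1]\to(0,\infty)$. We say that $X$ \emph{crosses} $b$ if $X_t>b(t)$ for arbitrarily small $t$. By Blumenthal's law this event has probability 0 or 1, and $\limsup_{t\downarrow0}X_t/b(t)$ is almost surely (a.s.) constant. We ask two questions: what is this constant, and, when it equals 1, is $b$ crossed?

Bertoin, Doney and Maller \cite{bdm} determined when $\limsup_{t\downarrow0}X_t/t^\kappa$ is infinite, for every $\kappa>0$, and found its value for $\kappa=1/2$. For $1/2<\kappa<1$ their Theorem 3.1 tells whether the limsup is zero, positive and finite, or infinite, but does not give the value in the middle case. They also raised the issue of general norming functions. Savov \cite{sav2} obtained such a trichotomy for general $b$ under mild regularity conditions. He also constructed a norming function for which, under an integrability condition, the limsup lies in $[1,1.8]$. In the two-sided problem, exact values for regular $b$ are due to Savov \cite{sav1} and Einmahl \cite{ein}; see also K\"uhn \cite{kuhn}. For arbitrary $b$ there is Khintchine's two-sided criterion \cite{khin}, which loses constant factors. Related one-sided results for random walks are in Martikainen \cite{mart}.

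For Brownian motion the second question is answered by Kolmogorov's test, whose analogue for random walks with finite variance is due to Feller \cite{fel}. Completely asymmetric stable processes are treated by Breiman \cite{brei} and Mijnheer \cite{mijn}. When $X$ has no positive jumps, both questions can be transferred to the lower envelope of a subordinator, studied by Zhang \cite{zhang}, Jain and Pruitt \cite{jp}, and Pruitt \cite{pru}, who gave an integral test. Our results for that special case, and Theorem \ref{th3}(ii) below, are close relatives of that work.

Here we answer the first question with no assumption on $X$ or $b$. We answer the second with no assumption on $X$, for boundaries that are not too close to linear and satisfy a mild growth condition. The statements are in Sections \ref{s2} and \ref{s3}, and the proofs in Sections \ref{s4} and \ref{s5}. Throughout, $\inf\emptyset=\infty$, and $c,C$ are positive constants that do not depend on $t$ and may change from line to line.

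\section{The Value of the Limsup}\label{s2}

Write $x^+=\max(x,0)$.

\begin{thm}\label{th1}
For every L\'evy process $X$ and every boundary $b$, a.s.,
\begin{equation}\label{main}
\limsup_{t\downarrow0}\frac{X_t^+}{b(t)}
=\inf\Big\{a>0:\ I(a):=\int_0^1P(X_t>ab(t))\frac{\dd t}{t}<\infty\Big\}.
\end{equation}
\end{thm}

Applying this to $X$ and $-X$ gives:

\begin{cor}\label{cor1}
Formula \eqref{main} remains true with $X_t^+$ and $X_t$ replaced by $|X_t|$.
\end{cor}

\begin{remark}\rm
Theorem \ref{th1} is a counterpart for curved boundaries of Rogozin's criterion \cite{rog}, that 0 is regular for $(0,\infty)$ iff $\int_0^1P(X_t>0)\dd t/t=\infty$. It needs no lower bound on $P(X_t>-\veps b(t))$, so $X_t/b(t)$ may tend to $-\infty$ in probability. Corollary \ref{cor1} shows that the factors $1/4$ and $8$ in the version of Khintchine's lemma in \cite{gkm} can both be replaced by 1. This answers a question asked there.
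\end{remark}

To express the answer through the triplet, define for $\theta\ge0$
\begin{equation}\label{psi}
\psi(\theta)=\frac{\sigma^2\theta^2}{2}+\int_{[-1,1]}\big(\e^{-\theta|x|}-1+\theta|x|\big)\Pi({\rm d}x).
\end{equation}
This is the Laplace exponent of the centred process obtained by directing all jumps of $X$ downwards. Put
\[
L_b(t)=\sup_{\theta\ge0}\{\theta b(t)-t\psi(\theta)\}\in[0,\infty].
\]
We will use the following condition.

\medskip\noindent{\bf (H)} At least one of the following holds: (H1) $b(t)/t^\alpha$ is nondecreasing for some $\alpha>0$; (H2) $\inf_t b(t)/\sqrt t>0$; (H3) $X$ has no positive jumps.

\begin{thm}\label{th2}
Assume (H), and that $b(t)/t$ is nonincreasing and tends to $\infty$ as $t\downarrow0$. If
\begin{equation}\label{jump}
\int_0^1\pip(b(t))\dd t=\infty,
\end{equation}
then $\limsup_{t\downarrow0}X_t/b(t)=\infty$ a.s. Otherwise, a.s.,
\[
\limsup_{t\downarrow0}\frac{X_t}{b(t)}
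=\inf\Big\{a>0:\ J(a):=\int_0^1\e^{-L_{ab}(t)}\frac{\dd t}{t}<\infty\Big\}.
\]
\end{thm}

For power laws there is a closed form. Given $f\ge0$ and $\kappa\ne1$, put
\[
\lambda_\kappa(f)=\inf\Big\{\lambda>0:\int_1^\infty\exp\Big(-\lambda\Big(\frac{\theta}{f(\theta)^\kappa}\Big)^{\frac1{1-\kappa}}\Big)\frac{\dd\theta}{\theta}<\infty\Big\}
\]
and
\[
c_\kappa(f)=\kappa^{-\kappa}\,|1-\kappa|^{\kappa-1}\,\lambda_\kappa(f)^{1-\kappa}\in[0,\infty].
\]

\begin{thm}\label{th3}
(i) Let $0<\kappa<1$. Then $\limsup_{t\downarrow0}X_t/t^\kappa$ a.s.\ equals $\infty$ if $\int_{(0,1]}x^{1/\kappa}\Pi({\rm d}x)=\infty$, and equals $c_\kappa(\psi)$ otherwise.

(ii) Let $\kappa>1$, $X\in bv$ and $\delta=0$, and suppose that $0$ is irregular for $(0,\infty)$. Then $\limsup_{t\downarrow0}X_t/t^\kappa=-c_\kappa(\Phi)$ a.s., where
$\Phi(\theta)=\int_{[-1,0)}(1-\e^{\theta x})\Pi({\rm d}x)$.
\end{thm}

\begin{remark}\rm
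Part (i) treats Theorems 2.2 and 3.1 of \cite{bdm} together and supplies the missing constant in the latter. For spectrally negative processes, the integral defining $\lambda_\kappa(\psi)$ occurs in the proof given there, where it is used only to distinguish the three cases.
\end{remark}

Table 1 combines Theorem \ref{th3} with the known cases. The rows for $X\notin bv$, $\kappa=1$ and $\delta\ne0$ are classical \cite{rog,b}. Theorem 3.2 of \cite{bdm} says that for $\kappa>1$, $X\in bv$ and $\delta=0$ the limsup is $\infty$ if
\begin{equation}\label{old}
\int_{(0,1]}\frac{\Pi({\rm d}x)}{x^{-1/\kappa}+x^{-1}\int_0^x\Pi((-\infty,-y))\dd y}=\infty,
\end{equation}
and is at most 0 otherwise. Regularity of 0 for $(0,\infty)$ is characterised in terms of $\Pi$ in \cite{b2}.

\begin{center}
{\bf Table 1}\\[6pt]
\begin{tabular}{|l|l|}\hline
Case & $\limsup_{t\downarrow0}X_t/t^\kappa$\\ \hline
$\kappa<1$, $\int_{(0,1]}x^{1/\kappa}\Pi({\rm d}x)=\infty$ & $\infty$\\
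$\kappa<1$, $\int_{(0,1]}x^{1/\kappa}\Pi({\rm d}x)<\infty$ & $c_\kappa(\psi)$\\
$\kappa\ge1$, $X\notin bv$ & $\infty$\\
$\kappa=1$, $X\in bv$ & $\delta$\\
$\kappa>1$, $X\in bv$, $\delta\ne0$ & ${\rm sign}(\delta)\,\infty$\\
$\kappa>1$, $X\in bv$, $\delta=0$, \eqref{old} holds & $\infty$\\
$\kappa>1$, $X\in bv$, $\delta=0$, \eqref{old} fails, 0 regular & $0$\\
$\kappa>1$, $X\in bv$, $\delta=0$, 0 irregular & $-c_\kappa(\Phi)$\\ \hline
\end{tabular}
\end{center}

\section{Crossing the Boundary Itself}\label{s3}

Define
\[
K(b)=\int_0^1\sqrt{1+L_b(t)}\;\e^{-L_b(t)}\,\frac{\dd t}{t},
\]
where the integrand is 0 when $L_b(t)=\infty$.

\begin{thm}\label{th4}
Let $X$ be any L\'evy process. Assume (H), and that $b(t)/t^{1-\eta}$ is nonincreasing for some $\eta\in(0,1)$. Then $X$ crosses $b$ a.s.\ if
\[
\int_0^1\pip(b(t))\dd t+K(b)=\infty,
\]
and a.s.\ does not cross $b$ otherwise.
\end{thm}

Since $\psi$ is the same for $X$ and $-X$, we obtain:

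\begin{cor}\label{cor2}
Let $a>0$, $0<\kappa<1$ and $b(t)=at^\kappa$. Then $X$ crosses $b$ iff $\int_{(0,1]}x^{1/\kappa}\Pi({\rm d}x)+K(b)=\infty$, and $|X|$ crosses $b$ iff $\int_{[-1,1]}|x|^{1/\kappa}\Pi({\rm d}x)+K(b)=\infty$.
\end{cor}

\begin{remark}\rm
(i) If $b(t)/\sqrt t$ is nonincreasing, all the hypotheses hold and \eqref{jump} fails, whatever $X$ is. Then $K(b)$ alone decides, and $X$ and $-X$ cross the same such boundaries. This extends the symmetry found in \cite{bdm} at $\kappa=1/2$. For standard Brownian motion $L_b(t)=b(t)^2/2t$, and we recover Kolmogorov's test.

(ii) The critical boundary may or may not be crossed. Write $\log_k$ for the $k$-fold logarithm. Let $\sigma=0$ and, for small $x$,
\[
V(x):=\int_{|y|\le x}y^2\Pi({\rm d}y)=\big(\log_2(1/x)+\beta\log_3(1/x)\big)^{-1}.
\]
Then $2\psi(\theta)/\theta^2=V(1/\theta)+O(1/\log\theta)$, so $b(t)=a\sqrt t$ has $L_b(t)=a^2/(2V(\sqrt t))+o(1)$. Thus $\limsup_{t\downarrow0}X_t/\sqrt t=\sqrt2$ for every $\beta$, but $\sqrt{2t}$ is crossed iff $\beta\le3/2$.

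(iii) Condition (H) cannot be dropped from Theorem \ref{th2} or \ref{th4}. Let $\gamma=\sigma=0$, $t_n=2^{-2^n}$ and $x_n=t_n^{2/3}$, and let $\Pi$ have mass $1/(\sqrt n\,t_n)$ at $x_n$, $n\ge1$. Put
\[
b(t)=\tfrac32\inf_n x_n\max\big(1,(t/t_n)^{3/4}\big).
\]
Then $b(t)/t^{3/4}$ is nonincreasing, and $b=\frac32x_n$ on $[t_n^{10/9},t_n]$, so \eqref{jump} fails. For $t\in[t_{n+1},t_n]$, bound the integrand in \eqref{psi} by $\theta x_k$ for $k\le n$ and by $(\theta x_k)^2$ for $k>n$. This gives $t\psi(\theta)\le Cn^{-1/2}(\theta b(t)+\theta^2t\,t_{n+1}^{1/3})$. Hence $L_b(t)\ge c\sqrt n\,(t/t_{n+1})^{1/3}$ for large $n$, and $K(b)<\infty$. However, for $t\in[t_n/2,t_n]$, two jumps of size $x_n$ occur by time $t$ with probability at least $c/n$. The remaining part of $X_t$ is $o(x_n)$ in probability. So Theorem \ref{th1} gives $\limsup_{t\downarrow0}X_t/b(t)\ge4/3$.
\end{remark}

\noindent{\bf Concluding Remarks.} Corollary \ref{cor2}, Table 1 and \cite{b2} (for $\kappa=1$, $a=\delta$) together decide the crossing of $at^\kappa$ for all $a,\kappa>0$ and all $X$. We have not found an exact crossing test for every boundary. For boundaries such as $t\log(1/t)$, Theorems \ref{th1} and \ref{th2} give the limsup, but Theorem \ref{th4} does not apply. A test there must involve $\gamma$, as the behaviour of the completely asymmetric Cauchy process shows \cite{mijn}. Nor do we treat the critical negative boundary in Theorem \ref{th3}(ii).

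\section{Proofs for Section \ref{s2}}\label{s4}

\subsection{Proof of Theorem \ref{th1}}

We transfer the problem to the ladder process, both of whose coordinates are monotone.

\begin{lem}\label{sub}
Let $(\tau,H)$ be a bivariate subordinator with $\tau$ strictly increasing and $EH_1<\infty$. Let $b$ be positive, nondecreasing and right-continuous on $(0,\infty)$, and put $p_a(u)=P(H_u>ab(\tau_u))$. Then, a.s.,
\[
\limsup_{u\downarrow0}\frac{H_u}{b(\tau_u)}=\inf\Big\{a>0:\int_0^1p_a(u)\frac{\dd u}{u}<\infty\Big\}.
\]
\end{lem}

\pf{Lemma \ref{sub}}
Let $\mathcal G_u=\sigma((\tau_s,H_s):s\ge u)$. By exchangeability of the increments,
\begin{equation}\label{rev}
E(H_v\mid\mathcal G_u)=(v/u)H_u,\qquad 0<v\le u.
\end{equation}

Suppose the integral converges for $a$, and let $a'>a$. Choose $r<1$ with $1-r^2\le(1-a/a')/2$, and put $A_u=\{H_u>a'b(\tau_u)\}$. Let $u\in[r^{n+1},r^n)$ and $v\in[r^{n+2},r^{n+1}]$. By \eqref{rev} and Markov's inequality for $H_u-H_v$, on $A_u$ we have
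\[
P\big(H_v>(a/a')H_u\mid\mathcal G_u\big)\ge1/2.
\]
When $A_u$ and this last event both occur, $H_v>ab(\tau_u)\ge ab(\tau_v)$.

Take a finite subset of $[r^{n+1},r^n)$ and decompose according to its largest element $u$ for which $A_u$ occurs. The event that this element is $u$ lies in $\mathcal G_u$. Letting the finite set increase to a dense one and using right-continuity,
\[
P\big(A_u\text{ for some }u\in[r^{n+1},r^n)\big)\le2p_a(v).
\]
Average over $v$ with respect to ${\rm d}v/v$ and sum over $n$. The Borel--Cantelli lemma shows that the limsup is at most $a'$.

Conversely, suppose the limsup, which is a.s.\ constant, is less than $a'$, where $a'<a$. Put $\xi=1-a'/a$. Choose $w>0$ such that the event
\[
G=\{H_v\le a'b(\tau_v)\text{ for all }v\in(0,w]\}
\]
has probability at least $1/2$. Choose $r\in(0,1)$ with $r/(1-r)\le\xi/4$. Fix $u_0\in(0,w]$, and put $u_n=u_0r^n$ and $E_n=\{H_{u_n}>ab(\tau_{u_n})\}$. Let $G_n$ be the event $G$ for the increments of $(\tau,H)$ after time $u_n$. It is independent of $E_n$.

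If $m<n$, then on $G_n\cap E_m$ we have
\[
H_{u_m}-H_{u_n}\le a'b(\tau_{u_m})<(1-\xi)H_{u_m},
\]
so that $H_{u_n}>\xi H_{u_m}$. By \eqref{rev}, $P(G_n\cap E_m)\le\xi^{-1}r^{n-m}P(E_m)$. Therefore
\[
P\Big(E_n\setminus\bigcup_{m<n}E_m\Big)\ge\frac12P(E_n)-\frac1\xi\sum_{m<n}r^{n-m}P(E_m).
\]
The events on the left are disjoint. Summing over $n\le N$ gives $1\ge\frac14\sum_{n\le N}P(E_n)$, so $\sum_np_a(u_0r^n)\le4$. Integrating over $u_0\in(rw,w]$ with respect to ${\rm d}u_0/u_0$ gives $\int_0^wp_a(u)\dd u/u<\infty$.
\bbox

\pf{Theorem \ref{th1}}
If 0 is irregular for $(0,\infty)$, both sides of \eqref{main} vanish, by Rogozin's criterion. So assume that it is regular. Adding an independent Poisson process affects neither side, so we may assume $EX_1>0$.

Put $b(t)=b(1)$ for $t>1$. Replacing $b(t)$ by $b(t+)$ does not change $I(a)$. Nor does it change the limsup, because $X$ is a.s.\ continuous at each of the countably many discontinuities of $b$. So let $b$ be right-continuous.

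The ascending ladder process $(\tau,H)$, where $H_u=X_{\tau_u}$, is then an unkilled bivariate subordinator with bounded jumps in $H$ and with $\tau$ strictly increasing \cite[Ch.\ VI]{b}. By Fristedt's formula \cite[Cor.\ VI.10]{b}, its Laplace exponent $k$ satisfies
\[
\log k(y,z)={\rm const}+\int_0^\infty\!\!\int_{[0,\infty)}(\e^{-t}-\e^{-yt-zx})P(X_t\in{\rm d}x)\frac{\dd t}{t}.
\]
By Frullani's integral, also $\log k(y,z)=\int_0^\infty(\e^{-u}-E\e^{-y\tau_u-zH_u})\dd u/u$. Differentiating in $y$ and inverting the Laplace transforms gives the known identity
\[
\int_0^\infty P(\tau_u\in{\rm d}t,H_u\in{\rm d}x)\frac{\dd u}{u}=P(X_t\in{\rm d}x)\frac{\dd t}{t},\qquad t>0,\ x\ge0.
\]
Both $\int_0^1P(\tau_u>1)\dd u/u$ and $\int_1^\infty P(\tau_u\le1)\dd u/u$ are finite. So $I(a)<\infty$ iff $\int_0^1p_a(u)\dd u/u<\infty$.

It remains to check that $\limsup X_t^+/b(t)=\limsup H_u/b(\tau_u)$. The inequality $\ge$ is clear. If $X_t>ab(t)$ with $a>0$, pick a rational $x\in(ab(t),X_t)$, and let $T_x\le t$ be the first passage time above $x$. By regularity and the strong Markov property, local time at the supremum increases immediately after $T_x$. So $T_x=\tau_u$ for some $u>0$, and $H_u\ge x>ab(\tau_u)$. This gives $\le$, and Lemma \ref{sub} completes the proof.
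\bbox

\subsection{Proof of Theorem \ref{th2}}

The hypotheses of Theorem \ref{th2} are in force in this subsection. In particular $b$ is continuous. The case $\psi\equiv0$ is trivial, and we exclude it from now on.

We have $\psi(0)=\psi'(0)=0$, and $\psi''$ is positive and nonincreasing. Hence
\begin{equation}\label{facts}
\theta^2\psi''(\theta)\le\theta\psi'(\theta),\qquad\psi(\theta)\le\theta\psi'(\theta)\le2\psi(\theta).
\end{equation}
The function $R(\theta):=\theta\psi'(\theta)-\psi(\theta)$ is increasing, and $L_b(t)=tR(\theta)$ when $t\psi'(\theta)=b(t)$. If $a<a'$, then $L_{ab}(u)\le L_{a'b}(t)$ for $t\le u\le ta'/a$. Consequently
\begin{equation}\label{summ}
J(a)<\infty\ \Longrightarrow\ \sum_n\ \sup_{r^{n+1}<t\le r^n}\e^{-L_{a'b}(t)}<\infty\qquad(a'>a,\ 0<r<1).
\end{equation}

\begin{lem}\label{int}
Suppose \eqref{jump} fails. For a suitable $p>0$, the functions
\[
\veps(t)=t+t\int_{(0,1]}\min\Big(1,\frac{x}{b(t)}\Big)^p\,\Pi({\rm d}x),\quad
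\zeta(t)=\frac{t}{b(t)}\Big(|\gamma|+\int_{x>b(t)}x\,\Pi({\rm d}x)\Big)
\]
satisfy $\int_0^1\veps(t)\dd t/t<\infty$ and $\zeta(t)\to0$ as $t\downarrow0$. If $b(t)/t^{1-\eta}$ is nonincreasing for some $\eta\in(0,1)$, then also $\int_0^1\zeta(t)\dd t/t<\infty$.
\end{lem}

\pf{Lemma \ref{int}}
We have $\int_0^1\pip(yb(t))\dd t\le Cy^{-q}$ for $0<y\le1$. Under (H1) this holds with $q=1/\alpha$, because $yb(t)\ge b(y^{1/\alpha}t)$. Under (H2) or (H3) it holds with $q=2$. Since $\veps(t)/t=1+\int_0^1py^{p-1}\pip(yb(t))\dd y$, we may take $p=q+1$.

Let $b^\leftarrow(x)$ be the Lebesgue measure of $\{t:b(t)<x\}$, so that $\int_{(0,1]}b^\leftarrow\dd\Pi<\infty$. For $b(t)<x\le b(1)$ we have $tx/b(t)\le b^\leftarrow(x)$. Dominated convergence therefore gives $\zeta(t)\to0$. Under the last hypothesis, $\int_0^1\dd t/b(t)<\infty$, and $\int_{\{b(t)<x\}}x\dd t/b(t)\le b^\leftarrow(x)/\eta$ for $x\le b(1)$. Integrating against $\Pi$ gives the last claim.
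\bbox

Both $\veps(t)/t$ and $\zeta(t)/t$ are nonincreasing. So integrability of either function against ${\rm d}t/t$ makes its suprema over dyadic intervals summable. In particular $\veps(t)\to0$.

\begin{prop}\label{big}
If $\limsup_{t\downarrow0}X_t/b(t)<\infty$ a.s., then \eqref{jump} fails.
\end{prop}

\pf{Proposition \ref{big}}
Only the case (H1) needs proof. We may take $\gamma=0$. Let $a>0$ exceed the limsup, so that $I(a)<\infty$ by Theorem \ref{th1}.

Put $m(t)=E|X_t|=2EX_t^+$. Then $m$ is nondecreasing and $m(t)/t$ is nonincreasing. Symmetrisation and Khintchine's inequality give $m(Nt)\ge\sqrt{N/8}\,m(t)$ for integers $N\ge1$. Let $d=ab+2m$.

Fix $t$ and put $\mu(t)=\min(t\pip(d(t)),1/4)$. Mark the jumps exceeding $d(t)$ by independent thinning, so that the number $\nu$ of marked jumps in $[0,t]$ has mean $\mu(t)$. Let $X'$ be $X$ without these jumps. Since $P(X_t<-2m(t))\le1/2$,
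\begin{align*}
P(X_t>ab(t))&\ge P(\nu=1)P(X'_t\ge-2m(t))\\
&=\mu(t)P(\nu=0,\,X_t\ge-2m(t))\ge\mu(t)/4.
\end{align*}
So $\int_0^1\mu(t)\dd t/t<\infty$. If $\mu(t)=1/4$, then $\mu\ge1/8$ on $[t/2,t]$, which is impossible for small $t$. Hence $\int_0^1\pip(d(t))\dd t<\infty$.

For large $N$ we have $d(t/N)\le d_1(t):=d(t)/16$. So $\int_0^1\pip(d_1(t))\dd t<\infty$ as well. The dominated convergence argument in Lemma \ref{int} gives
\[
t\int_{x>d_1(t)}x\,\Pi({\rm d}x)=o(d(t)).
\]
Let $S$ be the supremum over $[0,t]$ of $X$ with the jumps exceeding $d_1(t)$ deleted. For small $t$, $P(S>ab(t))\le1/2$. The strong Markov property gives $P(S>k(ab(t)+d_1(t)))\le2^{-k}$ for $k\ge1$, so $ES\le2(ab(t)+d_1(t))$. Thus
\[
m(t)=2EX_t^+\le4ab(t)+d(t)/4+o(d(t)).
\]
This forces $m=O(b)$, and so $d=O(b)$. By (H1), $d(t/N)\le b(t)$ for a large $N$ and all small $t$. Hence \eqref{jump} fails.
\bbox

Now suppose that \eqref{jump} fails. Fix $B\ge1$. For given $t$, let $\widehat X\le X$ be the process obtained by deleting the positive jumps that exceed $b(t)/4B$. Then
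\begin{equation}\label{del}
P\big(\widehat X\ne X\text{ somewhere on }[0,2t]\big)\le C\veps(t).
\end{equation}
Define $\varphi$ by $E\e^{\theta\widehat X_u}=\e^{u\varphi(\theta)}$. Let $Q=Q_\theta$ be the Esscher transform with density process $Z_u=\exp(\theta\widehat X_u-u\varphi(\theta))$. Under $Q$, $\widehat X$ is a L\'evy process with mean $\varphi'(\theta)$ and variance $\varphi''(\theta)$ per unit time, and its L\'evy measure is multiplied by $\e^{\theta x}$.

The next lemma shows that, for the values of $\theta$ that matter, the sign of the small jumps is irrelevant.

\begin{lem}\label{trunc}
As $t\downarrow0$, uniformly over $\theta$ with $\max(\theta b(t),t\psi(\theta))\le B\log(1/\veps(t))$,
\begin{gather}
t\int_{0<x\le b(t)/4B}(\theta x)^3\e^{\theta x}\,\Pi({\rm d}x)=o(1),\label{third}\\
t\theta^k|\varphi^{(k)}(\theta)-\psi^{(k)}(\theta)|\le o(1)+2\theta b(t)\zeta(t),\qquad k=0,1,2.\label{close}
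\end{gather}
\end{lem}

\pf{Lemma \ref{trunc}}
Write $b=b(t)$, $\veps=\veps(t)$ and $h=\log(1/\veps)$. Split the integral in \eqref{third} at $x_0=b\veps^{1/2p}$.

For $x\le x_0$ we have $\theta x\le Bh\veps^{1/2p}=o(1)$. Since $y^2\le3(\e^{-y}-1+y)$ on $[0,1]$, this range contributes at most $Ch\veps^{1/2p}t\psi(\theta)=o(1)$. On the remaining range $\theta x\le h/4$, and $t\pip(x_0)\le\veps^{1/2}$. So it contributes at most $h^3\veps^{1/4}=o(1)$.

In \eqref{close} the Gaussian parts and the negative jumps cancel. With $y=\theta x$, a retained positive jump contributes $2(\sinh y-y)$, $2y(\cosh y-1)$ or $2y^2\sinh y$, for $k=0,1,2$ respectively. Each is at most $2y^3\e^y$, so \eqref{third} applies. A deleted jump contributes at most $2y$ in modulus. These jumps and the term $\gamma\theta$ therefore give at most $2\theta b\zeta(t)+2\theta b\,t\pip(b/4B)$, and the last term is $O(h\veps)=o(1)$.
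\bbox

\begin{prop}\label{marg}
Suppose \eqref{jump} fails, and let $0<a<a'$. For small $t$,
\begin{align}
P(X_t>a'b(t))&\le2\e^{-L_{ab}(t)}+C\veps(t),\label{up}\\
\e^{-L_{a'b}(t)}&\le CP(X_t>ab(t))+\veps(t).\label{low}
\end{align}
\end{prop}

\pf{Proposition \ref{marg}}
Keep the notation $b,h$ of the last proof, and take $B$ large, depending on $a$ and $a'$.

For \eqref{up}, put $d=a'-a$. Let $\theta$ maximise $F=\theta ab-t\psi(\theta)$ subject to $0\le\theta b\le2h/d$. As $F\ge0$, Lemma \ref{trunc} applies, and
\[
P(\widehat X_t>a'b)\le\e^{-\theta a'b+t\varphi(\theta)}\le2\e^{-F-d\theta b/2}.
\]
Either $\theta b=2h/d$, and the bound is at most $2\veps(t)$, or $F=L_{ab}(t)$ by concavity. Now use \eqref{del}.

For \eqref{low} we may assume $L_{a'b}(t)<h$. Put $d=(a'-a)/3$, $a_1=a+d$ and $\xi=d/a_1$. Since $\theta a_1b-t\psi(\theta)\le h-2d\theta b$, the left side has a maximiser $\theta^*$. It satisfies $t\psi'(\theta^*)=a_1b$ and $\theta^*b\le h/2d$.

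Let $\theta$ be the least number $\ge\theta^*$ such that $\mu:=t\theta\psi'(\theta)\ge16/\xi^2$. Then $\mu\ge\theta a_1b$, and either $\theta=\theta^*$ or $\mu=16/\xi^2$. In both cases Lemma \ref{trunc} applies, with errors $o(\mu)$. By \eqref{facts}, under $Q$ the variable $\theta\widehat X_t$ has mean $\mu+o(\mu)$ and variance at most $2\mu$. So $Q(|\theta\widehat X_t-\mu|<\xi\mu)\ge1/2$. On this event $\widehat X_t>ab$. Hence
\[
P(X_t>ab)\ge\tfrac12\exp\{-(1+2\xi)\mu+t\psi(\theta)\}.
\]
If $\theta=\theta^*$, then $(1+2\xi)\mu=\theta a'b$, and the exponent is at least $-L_{a'b}(t)$. Otherwise it is at least $-48/\xi^2$. Either way \eqref{low} follows.
\bbox

\pf{Theorem \ref{th2}}
The first assertion is Proposition \ref{big}. If \eqref{jump} fails, then Proposition \ref{marg} and Lemma \ref{int} show that $I$ and $J$ have the same threshold of convergence. Also $\limsup X_t/b(t)\ge0$, because $\limsup X_t/t$ equals $\delta$ or $+\infty$. Now apply Theorem \ref{th1}.
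\bbox

\subsection{Proof of Theorem \ref{th3}}

Write $g(\theta)=(\theta/f(\theta)^\kappa)^{1/(1-\kappa)}$, with $f=\psi$ in (i) and $f=\Phi$ in (ii).

\medskip\noindent(i) Apply Theorem \ref{th2} with $b(t)=t^\kappa$. If $\psi'$ is bounded, then $L_{ab}(t)=\infty$ for small $t$ and $g(\theta)\ge c\theta$, so both thresholds are 0. Suppose that $\psi'$ is unbounded. Put
\[
G_a(\theta)=\max_{t>0}\{\theta at^\kappa-t\psi(\theta)\}=(1-\kappa)\kappa^{\frac{\kappa}{1-\kappa}}a^{\frac1{1-\kappa}}g(\theta).
\]
The threshold in $a$ for convergence of $\widetilde J(a)=\int_1^\infty\e^{-G_a(\theta)}\dd\theta/\theta$ is $c_\kappa(\psi)$. We must show that $J$ has the same threshold.

The maximum is attained at $t(\theta)=(\kappa a\theta/\psi(\theta))^{1/(1-\kappa)}$, which decreases to 0. By \eqref{facts}, $|\theta t'(\theta)/t(\theta)|\le1/(1-\kappa)$. Since $L_{ab}(t(\theta))\ge G_a(\theta)$, finiteness of $\widetilde J(a)$ implies that of $J(a)$.

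Conversely, let $J(a)<\infty$ and $a<a_1<a_2$. Choose $r<1$ with $(a_2-a_1)r^\kappa\ge2(1-r)a_1$. Put $t_n=r^n$, and define $\theta_n\uparrow\infty$ by $t_n\psi'(\theta_n)=a_1t_n^\kappa$. Put $L_n=L_{a_1b}(t_n)=t_nR(\theta_n)\le a_1\theta_nt_n^\kappa$. By \eqref{summ}, $\sum\e^{-L_n}<\infty$. For $\theta\in[\theta_n,\theta_{n+1}]$, taking $t=t_{n+1}$ in the definition of $G_{a_2}$ gives
\[
G_{a_2}(\theta)\ge(a_2-a_1)\theta t_{n+1}^\kappa+t_{n+1}R(\theta_n)\ge L_n+(1-r)L_n\theta/\theta_n.
\]
So for large $n$ this interval contributes at most $C\e^{-L_n}$, and $\widetilde J(a_2)<\infty$.

\medskip\noindent(ii) The compound Poisson case is trivial. Otherwise, let $S_t$ be the sum of the moduli of the negative jumps up to time $t$. By \cite{b2}, irregularity implies that the sum of the positive jumps is $o(S_t)$ a.s. So we must prove $\liminf_{t\downarrow0}S_t/t^\kappa=c_\kappa(\Phi)$. Now put
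\[
F_a(\theta,t)=t\Phi(\theta)-\theta at^\kappa,\qquad
G_a(\theta)=\max_{t>0}F_a(\theta,t)=(\kappa-1)\kappa^{\frac{\kappa}{1-\kappa}}a^{\frac1{1-\kappa}}g(\theta).
\]
The coefficient of $g$ decreases in $a$ and equals $\lambda_\kappa(\Phi)$ at $a=c_\kappa(\Phi)$.

Let $0<a<c_\kappa(\Phi)$ and $\theta_n=r^{-n}$. On $[\theta_n,\theta_{n+1}]$ we have $g\le g(\theta_n)/r$. So $\sum\e^{-G_a(\theta_n)}<\infty$ when $r<1$ is close to 1. The maximisers $t_n=(\Phi(\theta_n)/\kappa a\theta_n)^{1/(\kappa-1)}$ decrease to 0, with $t_{n+1}\ge r^{1/(\kappa-1)}t_n$. Moreover $P(S_{t_n}\le at_n^\kappa)\le\e^{-G_a(\theta_n)}$. By the Borel--Cantelli lemma and monotonicity, the liminf is at least $ar^{\kappa/(\kappa-1)}$. Let $r\uparrow1$.

Conversely, suppose the liminf exceeds $a>0$. Then $T=\inf\{t:S_t<at^\kappa\}$ is positive, and $S_T=aT^\kappa$. By the law of large numbers, $T$ is finite under $P$ and under the Esscher transform with density $\e^{t\Phi(\theta)-\theta S_t}$. Hence $E\e^{F_a(\theta,T)}=1$. As $\theta\to\infty$ we have $F_a(\theta,T)\to-\infty$, so the event $\{F_a(\theta,T)<1\}$ contributes $o(1)$ to this expectation. Thus, for all large $\theta$,
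\[
\e^{-G_a(\theta)}\le2P(F_a(\theta,T)\ge1).
\]
On the event $\{F_a(\theta,T)\ge1\}$, put $y=\theta aT^\kappa$. Then $T\Phi(\theta)\ge1+y$, and so
\[
G_a(\theta)=c\big((T\Phi(\theta))^\kappa/y\big)^{\frac1{\kappa-1}}\ge c\max\big(y,y^{-\frac1{\kappa-1}}\big).
\]
By Fubini's theorem, for every $\xi>0$,
\[
\int_1^\infty\e^{-(1+\xi)G_a(\theta)}\frac{\dd\theta}{\theta}
\le C+2\int_0^\infty\exp\Big(-\xi c\max\big(y,y^{-\frac1{\kappa-1}}\big)\Big)\frac{\dd y}{y}<\infty.
\]
Therefore $a\le c_\kappa(\Phi)$.
\bbox

\section{Proofs for Section \ref{s3}}\label{s5}

We estimate the probability of crossing $b$ in short windows of time. The Esscher transform is combined with the Berry--Esseen bound, as in classical large deviation estimates (cf.\ \cite{jp}). Localising the first crossing is in the spirit of the tangent approximation for Brownian motion \cite{ler}. Since $\Pi$ is arbitrary, we must first show that times at which the normal approximation fails can be ignored.

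\subsection{Reduction to Regular Times}

Theorem \ref{th2} applies under the hypotheses of Theorem \ref{th4}. If \eqref{jump} holds, then $X$ crosses $b$. If $J(a)=\infty$ for some $a>1$, then $X$ crosses $b$, and $K(b)\ge J(a)=\infty$. So from now on we assume that \eqref{jump} fails and that $J(a)<\infty$ for all $a>1$.

Put $M=16/\eta$. Choose $\rho\in(1,2]$ so that $a_0:=\rho^{\eta/2}\le1+\e^{-8M}/M$, and choose $B$ with $(1-1/a_0)B\ge2\rho$. For $D_n=(2^{-n-1},2^{-n}]$, $n\ge1$, define
\[
\ell_n=\inf_{t\in D_n}\min\Big(\log\frac1{\veps(t)+\zeta(t)},\ L_{a_0b}(\rho t)\Big).
\]
By Lemma \ref{int} and \eqref{summ},
\begin{equation}\label{ell}
\sum_n\e^{-\ell_n}<\infty.
\end{equation}
In particular $\ell_n\to\infty$. We consider only small $t$. For $t\in D_n$ write $\ell=\ell_n$, $w=w(t)=2^{-n}/\ell_n$, $b=b(t)$ and $F(\theta)=\theta b-t\psi(\theta)$. Note that $t/\ell\le w\le2t/\ell$.

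\begin{lem}\label{curv}
If $\theta\psi'(\theta)\le MR(\theta)$, then $\theta^2\psi''(2\theta)\ge\e^{-8M}R(\theta)$.
\end{lem}

\pf{Lemma \ref{curv}}
With $y=\theta|x|$,
\[
R(\theta)=\sigma^2\theta^2/2+\int(1-\e^{-y}(1+y))\,\Pi({\rm d}x),
\]
and the integrand is at most $\min(1,y^2/2)$. Also $\theta\psi'(\theta)\ge\int y(1-\e^{-y})\Pi({\rm d}x)\ge2M\Pi(y>4M)$. So the range $y>4M$ contributes at most $R(\theta)/2$. Therefore
\[
R(\theta)\le\sigma^2\theta^2+\int_{y\le4M}y^2\,\Pi({\rm d}x)\le\e^{8M}\theta^2\psi''(2\theta).
\]
\bbox

Let $\mathcal N$ be the set of $t$ for which $F(\theta)\ge\rho\ell$ for some $\theta$ with $0\le\theta b\le B\ell$. The remaining times are called \emph{regular}, and form the set $\mathcal R$.

\begin{lem}\label{reg}
If $t\in\mathcal R$, there is a $\theta$ with $t\psi'(\theta)=b$, and
\[
\ell/2\le L_b(t)=F(\theta)\le2\ell,\qquad\ell/2\le\theta b\le B\ell,\qquad t\theta^2\psi''(\theta)\ge c\ell.
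\]
\end{lem}

\pf{Lemma \ref{reg}}
Put $s=b/t$, $s'=s/a_0$ and $\theta_1=B\ell/2b$. If $\psi'(\theta_1)\le s'$, then $F(\theta_1)\ge t\theta_1(s-s')\ge\rho\ell$, which is excluded. So $\psi'(\theta_0)=s'$ for some $\theta_0<\theta_1$. Since $a_0b(\rho t)/(\rho t)\le a_0\rho^{-\eta}s=s'$, we have
\[
\ell\le L_{a_0b}(\rho t)\le\rho tR(\theta_0).
\]
Now $F(\theta_0)=tR(\theta_0)+(a_0-1)t\theta_0s'$, and $M(a_0-1)\ge8\log\rho\ge\rho^2-1$. So $\theta_0s'\ge MR(\theta_0)$ would give $F(\theta_0)\ge\rho^2tR(\theta_0)\ge\rho\ell$, which is again excluded. Hence Lemma \ref{curv} applies at $\theta_0$, and
\[
\psi'(2\theta_0)-s'\ge\theta_0\psi''(2\theta_0)\ge\e^{-8M}s'/M\ge s-s'.
\]
Thus $\psi'(\theta)=s$ for some $\theta\in[\theta_0,2\theta_0]$, and $\theta b\le B\ell$. As $t\notin\mathcal N$, $F(\theta)<\rho\ell$. Finally $\theta b\ge F(\theta)=tR(\theta)\ge tR(\theta_0)\ge\ell/2$, and $t\theta^2\psi''(\theta)\ge t\theta_0^2\psi''(2\theta_0)\ge\e^{-8M}\ell/2$.
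\bbox

On $\mathcal N$ we have $L_b(t)\ge\rho\ell$, so the contribution of $\mathcal N$ to $K(b)$ is finite by \eqref{ell}. Put $q(t)=\e^{-L_b(t)}/\sqrt\ell$. By Lemma \ref{reg},
\begin{equation}\label{equiv}
K(b)<\infty\iff\int_{\mathcal R}q(t)\frac{\dd t}{w(t)}<\infty.
\end{equation}

\subsection{Crossing in a Window}

For each $t$, take $\theta$ from the definition of $\mathcal N$ or from Lemma \ref{reg}. Let $\widehat X,\varphi,Z,Q$ be as in Section \ref{s4}. Since $t\psi(\theta)\le\theta b\le B\ell$ and $\ell\zeta(t)\le\ell\e^{-\ell}$, Lemma \ref{trunc} applies and all its errors are $o(1)$. Put
\[
Y_u=\theta\widehat X_u,\qquad W_u=Y_u-u\theta\varphi'(\theta).
\]

Let $t\in\mathcal R$. Under $Q$, $W$ is a centred L\'evy process, and
\begin{equation}\label{mom}
t\theta\varphi'(\theta)=\theta b+o(1),\qquad c\ell u/t\le{\rm Var}_Q\,W_u\le C\ell u/t.
\end{equation}
Its L\'evy measure has third absolute moment $m_3\le C\ell/t$. This follows from \eqref{third} and the inequality $y^3\e^{-y}\le C(\e^{-y}-1+y)$.

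The distribution function of $W_u$ differs uniformly from the centred normal one with the same variance by at most $Cum_3/({\rm Var}_Q\,W_u)^{3/2}$. Indeed, as in \cite[Lemma 4.3]{bdm}, apply the Berry--Esseen theorem to $n$ equal increments and use $nE_Q|W_{u/n}|^3\to um_3$ \cite[Lemma 3.2]{ein}. For $t/2\le u\le t$ the bound is at most $C/\sqrt\ell$. Hence, for a sufficiently large constant $A$,
\begin{gather}
\sup_xQ(x\le Y_u\le x+1)\le C/\sqrt\ell,\qquad t/2\le u\le t,\label{conc}\\
Q(0<Y_t-\theta b\le A)\ge1/\sqrt\ell.\label{loc}
\end{gather}

\begin{prop}\label{winup}
The probability that $\widehat X_u>b(u)$ for some $u\in[t-w,t+w]$ is at most $C\e^{-\rho\ell}$ if $t\in\mathcal N$, and at most $Cq(t)$ if $t\in\mathcal R$.
\end{prop}

\pf{Proposition \ref{winup}}
In the window, $\theta b(u)\ge\theta b(1-w/t)\ge\theta b-2B$ and $|u\varphi(\theta)-t\psi(\theta)|\le C$. Let $S$ be the first time in the window at which $Y_u\ge\theta b-2B$, with $S=\infty$ if there is none. The probability in question is at most
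\[
P(S<\infty)=E_Q(Z_S^{-1};S<\infty)\le C\e^{-F(\theta)}E_Q\big(\e^{-|Y_S-\theta b|};S<\infty\big).
\]
This proves the claim for $t\in\mathcal N$.

For $t\in\mathcal R$, put $U=\sup_{|u-t|\le w}|Y_u-Y_{t-w}|$. It is independent of $Y_{t-w}$, and $E_QU\le C$ by \eqref{mom} and Doob's inequality. By \eqref{conc}, the last expectation is at most
\[
E_Q\exp\{-(|Y_{t-w}-\theta b|-U)^+\}\le C(1+E_QU)/\sqrt\ell.
\]
\bbox

\begin{prop}\label{winlow}
Suppose that $T:=\inf\{u:X_u>b(u)\}$ is a.s.\ positive. Then there is a constant $N$ such that $P(t-Nw\le T\le t)\ge cq(t)$ for all small $t\in\mathcal R$.
\end{prop}

\pf{Proposition \ref{winlow}}
Let $\widehat T\ge T$ be the corresponding time for $\widehat X$. The event that no jump is deleted in $[0,2t]$ is independent of $\widehat X$, and its probability tends to 1. So it suffices to prove the bound for $\widehat T$.

On the event $\Gamma=\{0<Y_t-\theta b\le A\}$ we have $\widehat T\le t$ and $Z_t^{-1}\ge c\e^{-L_b(t)}$. In view of \eqref{loc}, it is enough to show that
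\begin{equation}\label{goal}
Q(\Gamma,\ \widehat T<t-Nw)\le(C/N+o(1))/\sqrt\ell
\end{equation}
for each fixed $N\ge16A/\eta$, with $C$ independent of $N$.

Since $W_u/u$ is a reverse martingale, Doob's inequality and \eqref{mom} give
\begin{equation}\label{doob}
Q\big(|W_u|>\eta\ell u/8t\text{ for some }u\ge Nw\big)\le C/N.
\end{equation}
We consider three ranges for a time $u$ at which $\widehat X_u>b(u)$.

\smallskip\noindent\emph{(a) $u\le Nw$.} Let $\Gamma_1$ be the event that there is such a $u$. Then $P(\Gamma_1)\le P(T\le t)\to0$. Since $t\varphi(\theta)\ge-o(1)$, we have $Z_{Nw}\le2\e^{Y_{Nw}}$. So, for every $y$,
\[
Q(\Gamma_1)\le Q(Y_{Nw}>y)+2\e^yP(\Gamma_1).
\]
For fixed $N$, the $Q$-mean and $Q$-variance of $Y_{Nw}$ are bounded, by \eqref{mom}. Letting $t\downarrow0$ and then $y\to\infty$ gives $Q(\Gamma_1)\to0$.

\smallskip\noindent\emph{(b) $Nw\le u\le t/2$.} Here $b(u)/u\ge2^\eta b/t$, so
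\[
W_u>\big((2^\eta-1)\theta b-o(1)\big)u/t\ge\eta\ell u/8t.
\]
By \eqref{doob}, the event $\Gamma_2$ that there is such a $u$ has $Q(\Gamma_2)\le C/N$.

Both $\Gamma_1$ and $\Gamma_2$ are determined by the path on $[0,t/2]$. Applying \eqref{conc} to $Y_t-Y_{t/2}$ gives $Q(\Gamma\cap\Gamma_i)\le CQ(\Gamma_i)/\sqrt\ell$ for $i=1,2$.

\smallskip\noindent\emph{(c) $t/2\le u\le t-Nw$.} Put $v=t-u$. Then $b(u)\ge(u/t)^{1-\eta}b\ge(1-v/t+\eta v/2t)\,b$. So on $\Gamma$, since $\ell v/t\ge N\ge16A/\eta$,
\[
W_t-W_{t-v}<A-\big(\eta\theta b/2-o(1)\big)v/t\le-\eta\ell v/8t.
\]
Let $\Gamma_3$ be the event that $W_t-W_{t-v}<-\eta\ell v/8t$ for some $v\in[Nw,t/2]$. By time reversal and \eqref{doob}, $Q(\Gamma_3)\le C/N$. This event is determined by the increments on $[t/2,t]$. Applying \eqref{conc} to $Y_{t/2}$ gives $Q(\Gamma\cap\Gamma_3)\le CQ(\Gamma_3)/\sqrt\ell$.

\smallskip
The three estimates together prove \eqref{goal}.
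\bbox

\subsection{Proof of Theorem \ref{th4}}

Suppose that $K(b)<\infty$. Let $A_n$ be the event that $X_u>b(u)$ for some $u\in D_n$. Let $B_n$ be the event that $X$ has a jump exceeding $b(2^{-n-1})/4B$ by time $2^{-n+1}$. Then $\sum P(B_n)\le C\sum\veps(2^{-n-1})<\infty$.

On $A_n\setminus B_n$, the event in Proposition \ref{winup} occurs for a set of $t\in D_n$ of Lebesgue measure at least $w$. Therefore
\[
P(A_n\setminus B_n)\le C\ell_n\e^{-\rho\ell_n}+C\int_{\mathcal R\cap D_n}q(t)\frac{\dd t}{w(t)}.
\]
This is summable by \eqref{ell} and \eqref{equiv}. So a.s.\ $X$ does not cross $b$.

Conversely, suppose that a.s.\ $X$ does not cross $b$. Then $T>0$ a.s. For a small $t_0$, Proposition \ref{winlow} gives
\[
\int_{\mathcal R\cap(0,t_0)}q(t)\frac{\dd t}{w(t)}\le C\,E\int_0^{t_0}{\bf 1}_{\{T\le t\le T+Nw(t)\}}\frac{\dd t}{w(t)}.
\]
Since $Nw(t)\le t/2$ for $t<t_0$, the integrand vanishes outside $[T,2T]$. This interval meets at most two of the $D_n$. On each of them $w$ is constant, so each contributes at most $N$. Hence $K(b)<\infty$ by \eqref{equiv}. Blumenthal's law completes the proof.
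\bbox

\end{document}
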